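\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Lebeau--Robbiano Inequality in Fractional Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Lebeau--Robbiano spectral inequality for the integral fractional Laplacian $(-\Delta)^\beta$ with exterior Dirichlet condition, with a constant of the optimal order $\exp(C\lambda^{1/(2\beta)})$. It holds for every $\beta>0$, in every dimension, on bounded domains with a uniform interior ball condition, and for every observation set of positive measure. As a consequence, the fractional heat equation with $\beta>1/2$ is null controllable from any such set in any time. The proof diagonalizes the nonlocal problem into Helmholtz and Yukawa equations and continues the resulting potentials to complex discs that reach the boundary.
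\end{abstract}

\section{Introduction}
This paper deals with the integral fractional Laplacian on a bounded domain $\Omega\subset\R^d$. We consider its eigenvalue problem
\begin{align}\label{eq:evp}
(-\Delta)^\beta\varphi_j=\lambda_j\varphi_j\quad\text{in }\Omega,\qquad \varphi_j=0\quad\text{in }\R^d\setminus\Omega,
\end{align}
and the diffusion equation with a control $g$ acting on a subset $\omega\subset\Omega$,
\begin{align}\label{eq:heat}
\partial_t v+(-\Delta)^\beta v=\mathbf 1_\omega g\quad\text{in }\Omega\times(0,T),\qquad v=0\quad\text{in }(\R^d\setminus\Omega)\times(0,T),\qquad v(0)=v_0.
\end{align}
We ask how small a linear combination of the eigenfunctions with $\lambda_j\le\lambda$ can be on $\omega$, and whether every initial state $v_0$ can be steered to zero.

For $\beta=1$, both questions are answered by the spectral inequality of Lebeau and Robbiano, \cite{LR95,LZ98,JL99}: the norm of such a combination on $\Omega$ is at most $Ce^{C\sqrt\lambda}$ times its norm on $\omega$. Measurable sets $\omega$ are treated in \cite{AEWZ14}, and the clamped bi-Laplacian in \cite{LRR20}. For parabolic equations of higher integer order, observability is known on domains with analytic boundary, \cite{EMZ15}. The \emph{spectral} fractional Laplacian has the same eigenfunctions as the Laplacian, so the classical inequality yields null controllability for $\beta>1/2$, see \cite{MZ06,Mil06}.
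\bigskip

Much less is available for the integral operator. On an interval, \eqref{eq:heat} is null controllable for $1/2<\beta<1$ and not for $\beta\le1/2$, \cite{BH19}. The proof uses the eigenvalue asymptotics of \cite{Kwa12} and the theory of exponential sums. The multi-dimensional case is listed as an open problem in the survey \cite{BWZ22}. The closest result known to us is \cite{BWZ25}, where boundary controllability is obtained by multipliers, under the geometric condition on the control region that this method requires. We are not aware of an earlier spectral inequality for \eqref{eq:evp} with $d\geq2$ and arbitrary open $\omega$.

The classical argument lifts a sum of eigenfunctions to a harmonic function in one more variable, and this is not possible for solutions of \eqref{eq:evp}. Quantitative unique continuation for the fractional Laplacian, \cite{RS20}, requires both $u$ and $(-\Delta)^\beta u$ to be small on $\omega$. For a single eigenfunction the first condition implies the second. For a sum of eigenfunctions there is no such local relation.

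We prove the spectral inequality by adapting an idea from numerical analysis. Faustmann and Rieder \cite{FR23} solve fractional equations on $\R^d$ by diagonalizing the Caffarelli--Silvestre extension in the extended variable, following \cite{BMN19}. This gives a family of Helmholtz-type equations, whose solutions they represent by potentials in the region free of sources. We apply this mechanism to \eqref{eq:evp}, where the region free of sources is $\Omega$ itself. The explicit kernels give enough control of the holomorphic continuation to carry smallness from the interior up to the boundary by Taylor expansion. No Carleman estimate at the boundary and no boundary regularity of the eigenfunctions are used.

\subsection{Layout}
The rest of Section~1 fixes the setting and explains how the extension problem leads to our decomposition. Section~2 states the spectral inequality, its optimality, and the controllability theorem. In Section~3, sums of eigenfunctions are split into two parts, and each part is continued to the complex domain. Section~4 combines these estimates to prove the spectral inequality. Section~5 treats the control problem.

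\subsection{Notations}
The letter $C$ and the constants hidden in $\lesssim$ may depend on $d$, $\beta$, $\Omega$ and $\omega$. Any further dependence is shown by a subscript. We write $\norm{\cdot}$ for the norm of $L^2(\R^d)$ and $\widehat u$ for the unitary Fourier transform. Functions on a domain are extended by zero. $B_R(c)$ is the open ball in $\R^d$, and $\Sp$ is the unit sphere with its surface measure (the counting measure if $d=1$). For $\zeta\in\C^d$, $|\zeta|$ is the Hermitian norm and $\zeta\cdot\zeta=\sum_i\zeta_i^2$. A function is called holomorphic on a closed set if it is so in a neighborhood. We fix the integers
\[
m:=\lceil\beta\rceil,\qquad q:=2m+d+1,\qquad p:=q+d .
\]

\subsection{Assumptions on the model problem}
Let $d\ge1$ and $\beta>0$. We assume throughout:
\begin{enumerate}
\item $\Omega\subset\R^d$ is bounded, open and connected;
\item there is $r>0$ such that $\Omega$ is a union of open balls of radius $2r$;
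\item $\omega\subset\Omega$ is measurable and $|\omega|>0$.
\end{enumerate}
Every bounded $C^{1,1}$ domain satisfies the second condition. It also allows reentrant corners and slits, but it excludes convex corners.

Let $\widetilde H^\beta(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in $H^\beta(\R^d)$. The form $\int|\xi|^{2\beta}|\widehat u|^2d\xi$ on $\widetilde H^\beta(\Omega)$ defines a self-adjoint operator $A$ on $L^2(\Omega)$ with compact resolvent. Problems \eqref{eq:evp} and \eqref{eq:heat} are understood in terms of $A$. Its eigenvalues are $0<\lambda_1\le\lambda_2\le\dots$, the eigenfunctions $\varphi_j$ are orthonormal, and
\[
\VV_\lambda:=\operatorname{span}\{\varphi_j:\lambda_j\le\lambda\}.
\]

\subsection{Extension and diagonalization}\label{sec:motivation}
This subsection serves as motivation only. Let $\beta\in(0,1)$ and let $\varphi$ be an eigenfunction with eigenvalue $E$. Then $\varphi$ solves the full-space equation $(-\Delta)^\beta\varphi+s\varphi=f$ with $s=-E$ and a source $f$ that vanishes in $\Omega$. With $\alpha=1-2\beta$ and a constant $d_\beta>0$, the extension of \cite{CS07} satisfies
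\[
\operatorname{div}(y^\alpha\nabla\UU)=0\quad\text{in }\R^d\times\R^+,\qquad -d_\beta^{-1}\lim_{y\to0}y^\alpha\partial_y\UU+s\,\UU(\cdot,0)=f .
\]
As in \cite{FR23}, expand $\UU$ in the solutions $\psi$ of $-y^{-\alpha}(y^\alpha\psi')'=t\psi$ that satisfy the homogeneous Robin condition at $y=0$. The coefficient $w$ of $\psi$ then solves $(-\Delta+t)w=d_\beta\psi(0)f$, which is a homogeneous equation in $\Omega$.

In \cite{FR23} one has $s\ge0$ and finitely many discrete modes. Here $s<0$ and $y$ ranges over the half-line. There is one negative eigenvalue $t=-E^{1/\beta}$, which gives a Helmholtz mode, and a continuum $t>0$ of Yukawa modes. In Section~\ref{sec:diag} we verify the resulting expansion of $\varphi$ directly on the Fourier side, where it extends to all $\beta>0$.

\section{Main results}

\subsection{The spectral inequality}

\begin{theorem}\label{thm:main}
There is a constant $C=C(d,\beta,\Omega,\omega)$ such that
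\begin{align}\label{eq:main}
\norm{u}_{L^2(\Omega)}\le C\exp\big(C\lambda^{1/(2\beta)}\big)\,\norm{u}_{L^1(\omega)}\qquad\text{for all }\lambda>0\text{ and }u\in\VV_\lambda .
\end{align}
\end{theorem}

The power of $\lambda$ cannot be lowered on any admissible domain.

\begin{proposition}\label{prop:sharp}
Every $x_*\in\Omega$ is the center of a ball $B\subset\Omega$ with the following property. For all sufficiently large $\lambda$, there is $u\in\VV_\lambda\setminus\{0\}$ with
\[
\norm{u}_{L^\infty(B)}\le\exp\big(-\lambda^{1/(2\beta)}\big)\norm{u}_{L^2(\Omega)} .
\]
\end{proposition}

Both statements are proved in Section~\ref{sec:proof}.

\begin{remark}
For $\beta\in\N$, the operator $A$ is the polyharmonic operator with clamped boundary conditions. On smooth domains, the cases $\beta=1$ and $\beta=2$ go back to \cite{LR95,LZ98,JL99} and \cite{LRR20}. For integers $\beta\ge3$ and non-analytic boundaries, Theorem~\ref{thm:main} appears to be new as well.
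\end{remark}

\subsection{Observability and null controllability}

\begin{theorem}\label{thm:control}
Let $\beta>1/2$ and $\nu:=1/(2\beta-1)$. There is $C=C(d,\beta,\Omega,\omega)$ such that, with $C_T:=C\exp(CT^{-\nu})$, the following holds for all $T>0$ and $v_0\in L^2(\Omega)$:
\begin{enumerate}[(i)]
\item $\norm{e^{-TA}v_0}\le C_T\,\norm{e^{-TA}v_0}_{L^1(\omega)}^{1/2}\,\norm{v_0}^{1/2}$;
\item $\norm{e^{-TA}v_0}\le C_T\int_0^T\norm{e^{-tA}v_0}_{L^1(\omega)}\,dt$;
\item there is a control $g$ with $\norm{g}_{L^\infty(\omega\times(0,T))}\le C_T\norm{v_0}$ such that the solution of \eqref{eq:heat} satisfies $v(T)=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (iii) answers the multi-dimensional question of \cite{BWZ22} on interior controls for all connected $C^{1,1}$ domains, without any condition on the position of $\omega$. The hypothesis $\beta>1/2$ cannot be dropped, by the one-dimensional result of \cite{BH19}. Part (i) uses an observation at a single time.
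\end{remark}

\section{Diagonalization and holomorphic continuation}\label{sec:diag}
Put $k:=\lambda^{1/(2\beta)}$. Since $\VV_\lambda$ increases with $\lambda$, we may assume that $k$ exceeds any fixed constant. Constants and powers of $k$ can then be absorbed in factors $e^{Ck}$.

Up to the end of Section~\ref{sec:boundary}, we work on the dilated domain $D:=k\Omega$. Its eigenvalues are $E_j:=\lambda_j/\lambda$, and we denote its orthonormal eigenfunctions again by $\varphi_j$. We fix
\[
u=\sum_{E_j\le1}a_j\varphi_j .
\]
Then
\begin{align}\label{eq:basic}
\big\||\xi|^\beta\widehat u\big\|\le\norm{u},\qquad E_j\gtrsim k^{-2\beta},\qquad \#\{j:E_j\le1\}\lesssim k^d .
\end{align}
For the last bound, note that $\sum_j|\widehat\varphi_j(\xi)|^2\le(2\pi)^{-d}|D|$ by Bessel's inequality, while $\int_{|\xi|^{2\beta}\le2}|\widehat\varphi_j|^2\ge1/2$ whenever $E_j\le1$.

\subsection{Diagonalization}
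For $E,t>0$, define
\[
P(E):=\Big\{E^{1/\beta}e^{2\pi i\ell/\beta}:\ \ell\in\mathbb Z,\ -\tfrac\beta2<\ell\le\tfrac\beta2\Big\},\qquad
\sigma(t,E):=\frac1\pi\,\frac{t^\beta\sin\pi\beta}{t^{2\beta}-2Et^\beta\cos\pi\beta+E^2},
\]
with $\sigma:=0$ if $\beta\in\N$. Since $|\cos\pi\beta|<1$ for $\beta\notin\N$, we always have
\begin{align}\label{eq:sigma}
|\sigma(t,E)|\lesssim\frac{t^\beta}{(t^\beta+E)^2}\le t^{-\beta}.
\end{align}
The following identity is the expansion of Section~\ref{sec:motivation} at the level of symbols. It is a form of the classical formula for the resolvent of a fractional power, \cite{Kat60}. Related splittings into an oscillating and a decaying part appear in \cite{Kwa11,ZCV26}.

\begin{lemma}\label{lem:scalar}
For $E>0$ and $z>0$ with $z^\beta\ne E$, there holds
\[
\frac1{z^\beta-E}=\sum_{\mu\in P(E)}\frac{\mu}{\beta E}\,\frac1{z-\mu}+\int_0^\infty\frac{\sigma(t,E)}{z+t}\,dt .
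\]
\end{lemma}
\begin{proof}
For $\beta\in\N$, this is the partial fraction decomposition. Otherwise, take the principal branch of $z^\beta$ on $\C\setminus(-\infty,0]$. The left-hand side is bounded near $0$ and tends to zero at infinity. Its poles are the points $\mu\in P(E)$, with residues $\mu/(\beta E)$. Its boundary values at $-t\pm i0$ are complex conjugates with imaginary parts $\mp\pi\sigma(t,E)$. Cauchy's formula on a keyhole contour gives the claim.
\end{proof}

We collect the modes with parameter of modulus at most one in $u^\flat$ and the others in $u^\sharp$. Losing powers of $k$ in the bound for $u^\flat$ is harmless, but the bound for $u^\sharp$ has to be uniform in $k$.

\begin{lemma}\label{lem:split}
In $H^{-2m}(\R^d)$ we have $u=u^\flat+u^\sharp$, where:
\begin{enumerate}[(i)]
\item $u^\flat=\int_Iw_\iota\,d\iota$. Here $I$ is a finite disjoint union of points, with counting measure, and of copies of $(0,1)$. Each $w_\iota$ solves $(-\Delta-\mu_\iota)w_\iota=0$ in $D$ for some $\mu_\iota\in\C$ with $|\mu_\iota|\le1$, and
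\[
\int_I\norm{w_\iota}_{H^{-2m}(\R^d)}\,d\iota\lesssim k^{2\beta+d/2}\norm{u}.
\]
\item $u^\sharp=\int_1^\infty(-\Delta+t)^{-1}f^{(t)}dt$, where $f^{(t)}$ vanishes in $D$ and $\norm{f^{(t)}}_{H^{-2m}(\R^d)}\lesssim t^{-\beta}\norm u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E_j\le 1$. The distribution $f_j:=(-\Delta)^\beta\varphi_j-E_j\varphi_j$ on $\R^d$ vanishes in $D$, and $\norm{f_j}_{H^{-2m}}\le2$. We multiply the identity of Lemma~\ref{lem:scalar} at $z=|\xi|^2$ by $\widehat f_j(\xi)$ and obtain
\begin{align}\label{eq:modes}
\varphi_j=\sum_{\mu\in P(E_j)}w_{j,\mu}+\int_0^\infty\sigma(t,E_j)(-\Delta+t)^{-1}f_j\,dt,\qquad
\widehat w_{j,\mu}:=\frac{\mu}{\beta E_j}\,\frac{|\xi|^{2\beta}-E_j}{|\xi|^2-\mu}\,\widehat\varphi_j .
\end{align}
Write $\mu=E_j^{1/\beta}e^{i\vartheta}$ and $|\xi|^2=E_j^{1/\beta}s$. The multiplier defining $w_{j,\mu}$ has modulus $\beta^{-1}|s^\beta-1|/|s-e^{i\vartheta}|\lesssim1+s^\beta$, because $\vartheta$ takes finitely many values and the singularity for $\vartheta=0$ is removable. Hence $\norm{w_{j,\mu}}_{H^{-2m}}\lesssim E_j^{-1}$. Moreover, $(-\Delta-\mu)w_{j,\mu}$ is a multiple of $f_j$, and $|\mu|\le1$. By \eqref{eq:sigma},
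\[
\int_0^\infty|\sigma(t,E_j)|\,\norm{(-\Delta+t)^{-1}f_j}_{H^{-2m}}\,dt\lesssim\int_0^\infty\frac{t^{\beta-1}}{(t^\beta+E_j)^2}\,dt\lesssim E_j^{-1}.
\]

Now multiply \eqref{eq:modes} by $a_j$ and sum. Let $u^\flat$ consist of the terms $a_jw_{j,\mu}$ and the integrals over $(0,1)$. Then (i) follows from $\sum_j|a_j|E_j^{-1}\lesssim k^{2\beta+d/2}\norm u$, see \eqref{eq:basic}. The remainder has the form in (ii) with
\[
f^{(t)}=\sum_ja_j\sigma(t,E_j)f_j=(-\Delta)^\beta\sum_ja_j\sigma(t,E_j)\varphi_j-\sum_ja_jE_j\sigma(t,E_j)\varphi_j .
\]
By orthonormality and \eqref{eq:sigma}, the last two sums have $L^2$-norm $\lesssim t^{-\beta}\norm u$. Since $(-\Delta)^\beta:L^2\to H^{-2m}$ is bounded, (ii) follows.
\end{proof}

\subsection{The Helmholtz part}
A Helmholtz solution in a ball need not extend beyond the ball. Its spherical harmonic components of bounded degree do, and the next lemma quantifies this.

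\begin{lemma}\label{lem:helmholtz}
There is $\gamma=\gamma(d)\in(0,1/16)$ such that the following holds for every ball $B_R(c)\subset D$ with $R\ge2$.
\begin{enumerate}[(i)]
\item $u^\flat$ extends holomorphically to $\{\zeta\in\C^d:|\zeta-c|\le2\gamma R\}$, with $|u^\flat(\zeta)|\le e^{Ck}\norm u$.
\item Let $N\ge2R$ be an integer and $K$ a real polynomial on $\R^d$ of degree at most $N$. Then
\[
F^\flat(z):=\int_\Sp K(\theta)\,u^\flat(c+z\theta)\,d\theta,\qquad -R<z<R,
\]
extends holomorphically to $|z|\le3R/2$, with $|F^\flat(z)|\le e^{C(k+N)}\norm K_{L^2(\Sp)}\norm u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c=0$. We first consider a single solution $w$ of $(-\Delta-\mu)w=0$ in $D$ with $|\mu|\le1$ and $\norm w_{H^{-2m}(\R^d)}\le1$.

\textbf{Step 1:} The function $W(x,y):=w(x)e^{\sqrt\mu\,y}$ is harmonic in $D\times\R$. The mean value property, applied with a fixed radial mollifier supported in the unit ball of $\R^{d+1}$, gives $|W|\lesssim e^R$ on the ball of radius $R/2$ in $\R^{d+1}$. By the standard derivative estimates for harmonic functions, $w$ extends holomorphically to $|\zeta|\le2\gamma R$ for some $\gamma=\gamma(d)<1/16$, and $|w(\zeta)|\lesssim e^R$ there. The same argument with a smaller mollifier bounds $w$ on any compact subset of $D$, uniformly in $\mu$.

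\textbf{Step 2:} Let $w=\sum_jw_j$ be the Taylor expansion at $0$ into homogeneous polynomials of degree $j$. Step~1 gives $\norm{w_j}_{L^2(\Sp)}\lesssim e^R(2\gamma R)^{-j}$, and the equation gives $\Delta w_j=-\mu w_{j-2}$. On $\Sp$ we have $\Delta w_j=(j(j+d-2)+\Delta_\Sp)w_j$. For a spherical harmonic $Y$ of degree $\ell$, this implies
\[
(j-\ell)(j+\ell+d-2)\,(w_j,Y)_{L^2(\Sp)}=-\mu\,(w_{j-2},Y)_{L^2(\Sp)} .
\]
If $\ell\le N$ and $j\ge2N$, the factor on the left is at least $j^2/4\ge(2R)^2$. Let $\Pi$ be the orthogonal projection onto the spherical harmonics of degree at most $N$. We obtain $\norm{\Pi w_j}_{L^2(\Sp)}\le(2R)^{-2}\norm{\Pi w_{j-2}}_{L^2(\Sp)}$ for $j\ge2N$, and therefore
\[
(2R)^j\norm{\Pi w_j}_{L^2(\Sp)}\le\max_{i<2N}\,(2R)^i\norm{w_i}_{L^2(\Sp)}\lesssim e^R\gamma^{-2N}\qquad\text{for all }j\ge0 .
\]
Since $\Pi K=K$ on $\Sp$, the series $\sum_jz^j\int_\Sp Kw_j\,d\theta$ converges for $|z|<2R$ and is bounded by $e^{CN}\norm K_{L^2(\Sp)}$ for $|z|\le3R/2$. It agrees with $\int_\Sp K(\theta)w(z\theta)\,d\theta$ near $z=0$. The latter function is real analytic on $(-R,R)$, so the two agree on the whole interval.

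\textbf{Step 3:} By the local bounds of Step~1, the superposition in Lemma~\ref{lem:split}(i) holds pointwise in $D$. Integrating the estimates over $I$ and using $R\lesssim k$ proves both claims.
\end{proof}

\subsection{The Yukawa part}
The function $u^\sharp$ is a superposition of potentials of sources outside $D$. We continue it along the whole complexified diameter of a ball, with a bound that grows only polynomially.

\begin{lemma}\label{lem:yukawa}
There is a function $M:\R^d\to[0,\infty)$ with $\norm M+\sup M\lesssim\norm u$ such that the following holds for every ball $B_R(c)\subset D$ with $R\ge2$.
\begin{enumerate}[(i)]
\item $u^\sharp$ extends holomorphically to $\{\zeta\in\C^d:|\zeta-c|<R/8\}$, with $|u^\sharp(\zeta)|\lesssim R^q\norm u$.
\item For $\theta\in\Sp$, the function $z\mapsto u^\sharp(c+z\theta)$ extends holomorphically from $(-R,R)$ to $|z|<R$. For all $\eta\in(0,1]$, $|z|\le R-\eta/2$ and $x_0\in\R^d$,
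\[
|u^\sharp(c+z\theta)|\le C_\eta\,(1+|c+z\theta-x_0|)^q\,M(x_0).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h_t:=(1-\Delta)^{-m}f^{(t)}\in L^2(\R^d)$ and
\[
h:=\int_1^\infty|h_t|\,\frac{dt}t,\qquad M(x_0):=\int_{\R^d}\frac{h(x')}{(1+|x'-x_0|)^{d+1}}\,dx' .
\]
Lemma~\ref{lem:split}(ii) gives $\norm h\lesssim\norm u$, and Young's inequality gives the bounds for $M$. Let $c=0$.

\textbf{Step 1 (the kernel):} The fundamental solution of $-\Delta+t$ is $G_t(|x|)$, where
\[
G_t(\rho)=t^{d/2-1}G_1(\sqrt t\,\rho),\qquad G_1(\rho)=(2\pi)^{-d/2}\rho^{1-d/2}\int_0^\infty e^{-\rho\cosh s}\cosh\big((\tfrac d2-1)s\big)\,ds .
\]
The function $G_1$ is holomorphic for $\Re\rho>0$ and satisfies $|G_1(\rho)|\le G_1(\Re\rho)$. For $d\ge2$ this is visible from the formula, and for $d=1$ we have $G_1(\rho)=e^{-\rho}/2$. Since $G_1(s)\lesssim s^{-d}e^{-s/2}$ for $s>0$, we get $|G_t(\rho)|\lesssim t^{-1}(\Re\rho)^{-d}e^{-\Re\rho/2}$ for $t\ge1$. Cauchy's estimates on discs of radius $\eta/8$ yield
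\begin{align}\label{eq:kernel}
|G_t^{(j)}(\rho)|\le C_\eta\,t^{-1}e^{-\Re\rho/2}\qquad\text{for }t\ge1,\quad\Re\rho\ge\eta/4,\quad0\le j\le2m .
\end{align}

\textbf{Step 2 (the complex distance):} For $\zeta\in\C^d$ and $x'\in\R^d$, let $\rho(\zeta,x')$ be the principal square root of $(\zeta-x')\cdot(\zeta-x')$. We claim that in the following two cases the radicand is not in $(-\infty,0]$, and that
\begin{alignat}{2}
\Re\rho(z\theta,x')&\ge|x'|-|z|&\qquad&\text{if }\theta\in\Sp,\ z\in\C,\ |z|<|x'|,\label{eq:rho1}\\
\Re\rho(\zeta,x')&\ge|x'-x_0|/2&&\text{if }x_0\in\R^d,\ |x'-x_0|>4|\zeta-x_0|.\label{eq:rho2}
\end{alignat}
In the first case, the radicand equals $b_+b_-$ with $b_\pm=|x'|-ze^{\pm i\vartheta}$, where $\vartheta$ is the angle between $\theta$ and $x'$. Both factors have real part at least $|x'|-|z|>0$. Their arguments $\alpha_\pm\in(-\pi/2,\pi/2)$ satisfy $\cos^2\frac{\alpha_++\alpha_-}2\ge\cos\alpha_+\cos\alpha_-$. Hence $(\Re\rho)^2\ge\Re b_+\,\Re b_-$, which gives \eqref{eq:rho1}. In the second case, let $a=|\zeta-x_0|$ and $b=|x'-x_0|$. The real part of the radicand is
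\[
|\Re\zeta-x'|^2-|\Im\zeta|^2\ge(b-a)^2-a^2\ge b^2/2,
\]
and \eqref{eq:rho2} follows from $(\Re\rho)^2\ge\Re(\rho^2)$.

\textbf{Step 3 (the representation formula):} Choose a smooth radial cutoff $\chi$ that vanishes for $|x'|\le R-\eta/4$ and equals one for $|x'|\ge R-\eta/8$, with derivatives up to order $2m$ bounded by $C_\eta$. As $f^{(t)}$ vanishes in $B_R(0)$, we have $f^{(t)}=\chi f^{(t)}$. Consequently, for real $\zeta$ with $|\zeta|\le R-\eta/2$,
\begin{align}\label{eq:rep}
u^\sharp(\zeta)=\int_1^\infty\!\!\int_{\R^d}h_t(x')\,(1-\Delta_{x'})^m\big[\chi(x')\,G_t(\rho(\zeta,x'))\big]\,dx'\,dt .
\end{align}
Now let either $\zeta=z\theta$ with complex $|z|\le R-\eta/2$, or $\zeta\in\C^d$ with $|\zeta|<R/8$. By \eqref{eq:rho1}, respectively \eqref{eq:rho2} with $x_0=0$, we have $\Re\rho\ge\eta/4$ on the support of $\chi$. Since $\nabla_{x'}\rho=(x'-\zeta)/\rho$, the chain rule and \eqref{eq:kernel} give
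\[
\big|(1-\Delta_{x'})^m[\chi\,G_t(\rho)]\big|\le\frac{C_\eta}t\,(1+|x'-\zeta|)^{2m}e^{-\Re\rho/2}\le\frac{C_\eta}t\,\frac{(1+|\zeta-x_0|)^q}{(1+|x'-x_0|)^{d+1}}
\]
for every $x_0\in\R^d$. The second inequality follows from \eqref{eq:rho2} if $|x'-x_0|>4|\zeta-x_0|$, and from $q=2m+d+1$ otherwise.

Thus the integral in \eqref{eq:rep} converges absolutely, depends holomorphically on $z$, respectively $\zeta$, and is bounded by $C_\eta(1+|\zeta-x_0|)^qM(x_0)$. As $\eta$ is arbitrary, this proves (ii). The choice $\eta=1$, $x_0=0$ proves (i).
\end{proof}

The first parts of the two lemmas combine to an interior estimate for $u$.

\begin{corollary}\label{cor:analytic}
If $B_R(c)\subset D$ and $R\ge2$, then $u$ extends holomorphically to $\{\zeta\in\C^d:|\zeta-c|\le2\gamma R\}$, with $|u(\zeta)|\le e^{Ck}\norm u$.
\end{corollary}

\section{Proof of the spectral inequality}\label{sec:proof}
The main task is to show that $u$ cannot concentrate near $\partial D$ at a rate faster than $e^{-Ck}$. We do this by reduction to one complex variable.

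\subsection{An estimate in one complex variable}

\begin{lemma}\label{lem:onevar}
Let $R\ge4$, $\eta\in(0,1]$ and $R_1:=R-\eta/2$. Suppose that $F=F^\flat+F^\sharp$, where
\begin{itemize}
\item $F^\flat$ is holomorphic for $|z|\le3R/2$, with $|F^\flat(z)|\le M^\flat$;
\item $F^\sharp$ is holomorphic for $|z|\le R_1$, with $|F^\sharp(z)|\le M^\sharp(1+|z-R|)^q$;
\item $|F(z)|\le S$ for $|z|\le\gamma R$.
\end{itemize}
Then, for all integers $J\ge1$ and all $s\in[R-2\eta,R-\eta]$,
\[
|F(s)|\lesssim\gamma^{-J}S+e^{CR}(2/3)^JM^\flat+\eta^{-1}e^{-J\eta/(2R)}M^\sharp .
\]
\end{lemma}
\begin{proof}
We compensate for the growth of $F^\sharp$ by the polynomial
\[
Q(z):=\Big(\frac1{\lceil R\rceil}\sum_{j=0}^{\lceil R\rceil-1}(z/R_1)^j\Big)^{q+2}.
\]
We have $Q(s)\gtrsim1$, because $(s/R_1)^j\ge(1-2/R)^R\ge1/16$ for $j<R$. Moreover, $|Q|\le1$ for $|z|\le R_1$ and $|Q|\le e^{CR}$ for $|z|\le3R/2$. Summing the geometric series gives
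\[
|Q(z)|\le\min\big(1,\,2/|z-R_1|\big)^{q+2}\lesssim(1+|z-R|)^{-q-2}\qquad\text{for }|z|=R_1 .
\]
Let $T_J$ map a function to its Taylor polynomial of degree $J-1$ at $0$, and write
\[
QF=T_J(QF)+(1-T_J)(QF^\flat)+(1-T_J)(QF^\sharp).
\]
We evaluate at $s$. Cauchy's estimates on $|z|=\gamma R$ bound the first term by $S\sum_{j<J}\gamma^{-j}\le\gamma^{-J}S$. Cauchy's estimates on $|z|=3R/2$ bound the second by $e^{CR}M^\flat\sum_{j\ge J}(2/3)^j$. The third term equals
\[
\frac1{2\pi i}\oint_{|z|=R_1}\Big(\frac sz\Big)^J\,\frac{Q(z)F^\sharp(z)}{z-s}\,dz .
\]
On this circle, $|z-s|\ge\eta/2$ and $|s/z|^J\le e^{-J\eta/(2R)}$. Finally, $|QF^\sharp|\lesssim M^\sharp(1+|z-R|)^{-2}$, and the integral of $(1+|z-R|)^{-2}$ over the circle is bounded independently of $R$.
\end{proof}

\subsection{From the interior to the boundary}\label{sec:boundary}
From now on, $R:=rk\ge4$. Using the extension of Corollary~\ref{cor:analytic}, we measure the size of $u$ in the interior by
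\[
S(u):=\sup\big\{|u(c+z\theta)|:\ B_R(c)\subset D,\ \theta\in\Sp,\ z\in\C,\ |z|\le\gamma R\big\}.
\]

\begin{proposition}\label{prop:boundary}
There holds $\norm u\le e^{Ck}S(u)$.
\end{proposition}
\begin{proof}
Let $\eta\in(0,1]$ and $J\in\N$ be parameters, to be chosen at the end.

\textbf{Step 1 (angular smoothing):} Fix $x_0\in D$. By assumption, $x_0\in B_{2R}(c')\subset D$ for some $c'$. Choose $\theta_0\in\Sp$ with $x_0-c'=|x_0-c'|\theta_0$ and put $c:=x_0-R\theta_0$. Then $|c-c'|\le R$, so that
\[
B_R(c)\subset D,\qquad x_0=c+R\theta_0 .
\]
Let $n:=\lceil R/\eta\rceil$, and let $\vartheta$ denote the angle between $\theta\in\Sp$ and $\theta_0$. We use the classical Jackson kernel
\[
K(\theta):=c_n\Big(\frac{\sin(n\vartheta/2)}{\sin(\vartheta/2)}\Big)^{2p},\qquad\text{normalized by }\int_\Sp K\,d\theta=1 .
\]
It is an even trigonometric polynomial in $\vartheta$, hence a polynomial in $\theta\cdot\theta_0$, of degree at most $N:=pn$. Note that $2R\le N\lesssim R/\eta$. The quotient of sines has modulus at most $\min(n,\pi/\vartheta)$, and it is at least $2n/\pi$ for $\vartheta\le\pi/n$. Therefore
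\begin{align}\label{eq:jackson}
0\le K(\theta)\lesssim n^{d-1}(1+n|\theta-\theta_0|)^{-2p}.
\end{align}
Define $F(z):=\int_\Sp K(\theta)u(c+z\theta)\,d\theta$, and split $F=F^\flat+F^\sharp$ according to Lemma~\ref{lem:split}.

\textbf{Step 2 (bounding $F$ near the sphere):} We check the hypotheses of Lemma~\ref{lem:onevar}. Clearly $|F(z)|\le S(u)$ for $|z|\le\gamma R$. By Lemma~\ref{lem:helmholtz}(ii), we may take $M^\flat=e^{CR/\eta}\norm u$. Since $R\le n$,
\[
1+|z\theta-R\theta_0|\le(1+|z-R|)(1+n|\theta-\theta_0|),
\]
and \eqref{eq:jackson} gives $\int_\Sp K(\theta)(1+n|\theta-\theta_0|)^qd\theta\lesssim1$, because $2p-q>d-1$. By Lemma~\ref{lem:yukawa}(ii), we may therefore take $M^\sharp=C_\eta M(x_0)$. For $s\in[R-2\eta,R-\eta]$ we obtain
\begin{align}\label{eq:Fbound}
|F(s)|\lesssim\gamma^{-J}S(u)+e^{CR/\eta}(2/3)^J\norm u+C_\eta e^{-J\eta/(2R)}M(x_0).
\end{align}

\textbf{Step 3 (comparing $F$ with $u(x_0)$):} We have
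\[
u(x_0)-\frac1\eta\int_{R-2\eta}^{R-\eta}F(s)\,ds=\frac1\eta\int_{R-2\eta}^{R-\eta}\!\int_\Sp K(\theta)\big(u(x_0)-u(c+s\theta)\big)\,d\theta\,ds .
\]
Substitute $x=c+s\theta$, so that $dx=s^{d-1}ds\,d\theta$. In the region of integration, $s\ge R/2$ and $|x-x_0|\le2\eta(1+n|\theta-\theta_0|)$. By \eqref{eq:jackson} and $n\le2R/\eta$,
\[
\eta^{-1}s^{1-d}K(\theta)\lesssim\eta^{-d}(1+|x-x_0|/\eta)^{-2p}.
\]
Together with \eqref{eq:Fbound}, this shows
\begin{align}\label{eq:pointwise}
|u(x_0)|\lesssim O_\eta(x_0)+C_\eta e^{-J\eta/(2R)}M(x_0)+e^{CR/\eta}(2/3)^J\norm u+\gamma^{-J}S(u),
\end{align}
where
\[
O_\eta(x_0):=\int_{\R^d}\eta^{-d}(1+|\tau|/\eta)^{-2p}\,|u(x_0+\tau)-u(x_0)|\,d\tau .
\]
The right-hand side of \eqref{eq:pointwise} no longer depends on the choice of the ball.

\textbf{Step 4 (absorption):} Let $b:=\min(\beta,1)$. Plancherel's theorem and \eqref{eq:basic} give $\norm{u(\cdot+\tau)-u}\lesssim|\tau|^b\norm u$. Since $2p>d+1$, Minkowski's inequality yields $\norm{O_\eta}\lesssim\eta^b\norm u$. We take the $L^2(D)$-norm of \eqref{eq:pointwise} and use $\norm M\lesssim\norm u$ and $|D|^{1/2}\le e^{CR}$ to get
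\[
\norm u\le\Big(C\eta^b+C_\eta e^{-J\eta/(2R)}+e^{CR/\eta}(2/3)^J\Big)\norm u+e^{CR}\gamma^{-J}S(u).
\]
First fix $\eta$ such that $C\eta^b\le1/4$. Then take $J=\lceil LR\rceil$ with $L$ so large that the other two terms in the bracket are at most $1/4$ each, for all $R\ge4$. Neither $\eta$ nor $L$ depends on $k$ or $u$, so the claim follows.
\end{proof}

\subsection{Propagation of smallness in the interior}
We return to the original domain $\Omega$ and to $u\in\VV_\lambda$. After undoing the dilation, Corollary~\ref{cor:analytic} states that, whenever $B_a(c)\subset\Omega$ and $ka\ge2$,
\begin{align}\label{eq:analytic}
u\text{ is holomorphic and bounded by }\MM:=e^{Ck}\norm u\text{ on }\{\zeta\in\C^d:|\zeta-c|\le2\gamma a\}.
\end{align}
We combine this with the following known estimate.

\begin{proposition}[{\cite{Ves99}; see also \cite{AEWZ14}}]\label{prop:vessella}
Let $f$ be real analytic in $B_{2a}(c)$. Assume that, for some $\varrho\in(0,1]$ and all $j\geq 0$, every partial derivative of $f$ of order $j$ is bounded there by $\MM\,j!\,(\varrho a)^{-j}$. Let $\Sigma\subset B_a(c)$ have positive measure. Then
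\[
\norm f_{L^\infty(B_a(c))}\le C_0\,\MM^{1-\delta}\Big(\frac1{|\Sigma|}\int_\Sigma|f|\Big)^\delta,
\]
where $C_0$ and $\delta\in(0,1)$ depend only on $d$, $\varrho$ and $|\Sigma|/|B_a(c)|$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega':=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge r/2\}$ and $\varepsilon:=\sup_{\Omega'}|u|$. By \eqref{eq:analytic}, $\varepsilon\le\MM$. If $B_r(c)\subset\Omega$ and $\theta\in\Sp$, then $z\mapsto u(c+z\theta)$ is bounded by $\MM$ on the disc $|z|\le2\gamma r$ and by $\varepsilon$ on its real diameter. The two-constants theorem on the upper and lower half discs bounds it by $\MM^{1-\delta_0}\varepsilon^{\delta_0}$ for $|z|\le\gamma r$, with an absolute constant $\delta_0\in(0,1)$. Proposition~\ref{prop:boundary} now gives
\begin{align}\label{eq:interior}
\norm u\le e^{Ck}\MM^{1-\delta_0}\varepsilon^{\delta_0}.
\end{align}

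The set $\Omega'$ is compact and $\Omega$ is connected. Hence there are finitely many balls $B_a(x_i)$ with $B_{3a}(x_i)\subset\Omega$ whose union is connected, contains $\Omega'$, and meets $\omega$ in a set of positive measure. They depend only on $\Omega$ and $\omega$, and we may assume $ka\ge2$. By \eqref{eq:analytic} and Cauchy's estimates, Proposition~\ref{prop:vessella} applies to the real and imaginary parts of $u$ on each $B_{2a}(x_i)$, with $\varrho=\varrho(d)$.

We apply it first to a ball for which $\Sigma=\omega\cap B_a(x_i)$ has positive measure. We then pass through the other balls, each time taking for $\Sigma$ the intersection with a ball already treated. Since $\norm u_{L^1(\omega)}\lesssim\MM$, the finitely many resulting exponents may be replaced by the smallest one, $\delta_1>0$. Thus
\[
\varepsilon\lesssim\MM^{1-\delta_1}\norm u_{L^1(\omega)}^{\delta_1}.
\]
Inserting this in \eqref{eq:interior} gives $\norm u\le e^{Ck}\norm u^{1-\delta_0\delta_1}\norm u_{L^1(\omega)}^{\delta_0\delta_1}$, which implies \eqref{eq:main}.
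\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
By dilation, we find $\psi\in C_0^\infty(\R^d)\setminus\{0\}$ with $\norm{|\xi|^m\widehat\psi}\le\norm\psi$. For large $k$, there are $\gtrsim k^d$ translates of $\psi$ with disjoint supports in $k\Omega$. Every $w$ in their span satisfies $\norm{|\xi|^m\widehat w}\le\norm w$, because the $H^m$-seminorm is local. H\"older's inequality then gives $\norm{|\xi|^\beta\widehat w}\le\norm w$. By the min-max principle, $\dim\VV_\lambda\gtrsim k^d$.

Vanishing to order $j$ at $x_*$ imposes at most $j^d$ linear conditions. Hence some $u\in\VV_\lambda\setminus\{0\}$ vanishes at $x_*$ to an order $j\gtrsim k$. Fix $a$ with $B_a(x_*)\subset\Omega$. By \eqref{eq:analytic} and the Schwarz lemma on complex lines,
\[
|u(x)|\le\Big(\frac{|x-x_*|}{2\gamma a}\Big)^je^{Ck}\norm u\qquad\text{for }|x-x_*|\le2\gamma a .
\]
This is at most $e^{-k}\norm u$ on a ball around $x_*$ whose radius does not depend on $k$.
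\end{proof}

\section{Controllability}
The passage from a spectral inequality to null controllability goes back to \cite{LR95}. For completeness, we carry it out in the telescoping form of \cite{Mil10,PW13,AEWZ14}.

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Write $w(t):=e^{-tA}v_0$.

\textbf{Step 1:} For $\lambda>0$, the component of $w(T)$ orthogonal to $\VV_\lambda$ has norm at most $e^{-\lambda T}\norm{v_0}$. Theorem~\ref{thm:main}, applied to the component in $\VV_\lambda$, gives
\[
\norm{w(T)}\le Ce^{C\lambda^{1/(2\beta)}}\big(\norm{w(T)}_{L^1(\omega)}+e^{-\lambda T}\norm{v_0}\big).
\]
Since $2\beta>1$, Young's inequality yields $C\lambda^{1/(2\beta)}\le\lambda T/2+C'T^{-\nu}$. Therefore
\[
\norm{w(T)}\le Ce^{CT^{-\nu}}\big(e^{\lambda T/2}\norm{w(T)}_{L^1(\omega)}+e^{-\lambda T/2}\norm{v_0}\big).
\]
With $C\geq1$, this also holds for $\lambda\le0$, because $\norm{w(T)}\le\norm{v_0}$. Taking the infimum over $\lambda\in\R$ proves (i).

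\textbf{Step 2:} As $\norm{w(t)}$ is nonincreasing, it suffices to prove (ii) for $T\le1$. Put
\[
t_j:=(2/3)^{j/\nu}T,\qquad\ell_j:=t_j-t_{j+1},\qquad I_j:=\int_{t_{j+1}}^{t_j}\norm{w(t)}_{L^1(\omega)}\,dt .
\]
We apply (i) between the times $t_{j+1}$ and $t\in(t_j-\ell_j/2,\,t_j)$, take squares, and average over $t$. This gives
\[
\norm{w(t_j)}^2\le\varepsilon_j^{-1}I_j\,\norm{w(t_{j+1})},\qquad\varepsilon_j:=\exp(-C_1\ell_j^{-\nu}),
\]
with $C_1$ independent of $j$ and $T$. By the choice of the $t_j$, we have $\varepsilon_j^3=\varepsilon_{j+1}^2$. Hence
\[
\varepsilon_j^2\norm{w(t_j)}\le\big(I_j\,\varepsilon_j^3\norm{w(t_{j+1})}\big)^{1/2}\le I_j+\varepsilon_{j+1}^2\norm{w(t_{j+1})}.
\]
Summation over $j\ge0$ yields $\varepsilon_0^2\norm{w(T)}\le\int_0^T\norm{w(t)}_{L^1(\omega)}dt$, which is (ii).

\textbf{Step 3:} We may assume that all functions are real. By (ii), the map
\[
\big(e^{-(T-t)A}\phi\big)\big|_{\omega\times(0,T)}\longmapsto-(v_0,e^{-TA}\phi)_{L^2(\Omega)},\qquad\phi\in L^2(\Omega),
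\]
is a well-defined linear functional of norm at most $C_T\norm{v_0}$ on a subspace of $L^1(\omega\times(0,T))$. By the Hahn--Banach theorem, it is represented by some $g\in L^\infty(\omega\times(0,T))$ with the same bound. For this control, Duhamel's formula gives $(v(T),\phi)_{L^2(\Omega)}=0$ for all $\phi$, which proves (iii).
\end{proof}

\end{document}
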